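\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\one}{\mathbf 1}
\newcommand{\s}{\sigma}
\newcommand{\eps}{\varepsilon}
\newcommand{\Tmix}{T_{\rm mix}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}

\title[Plus boundary condition and mixing time on the cubic lattice]
{Glauber dynamics on the cubic lattice:\\ plus boundary condition and mixing time\\ up to the critical temperature}
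\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the stochastic Ising model on a cube of side $L$ in $\Z^3$ with $(+)$-boundary condition. We prove that at every temperature below the critical one the mixing time is at most $\exp(L^{o(1)})$. With free boundary the mixing time is exponential in $L^2$, and outside the perturbative regime no smaller power of $L$ was known for the $(+)$-boundary either. The proof assumes nothing about the fluctuations of interfaces. It constructs, one scale at a time, a direction in which an interface can be displaced at a small cost in free energy.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the effect of the $(+)$-boundary condition on the Glauber dynamics of the three-dimensional Ising model, in the whole region of phase coexistence.

On a cube of side $L$ in $\Z^d$ with free boundary and $\beta>\beta_c$, the dynamics has to create an interface in order to change phase, and the mixing time is exponential in $L^{d-1}$ \cite{Pi,Bo}. A $(+)$-boundary destabilizes the minus phase. A minus droplet should then shrink under its own curvature, and the mixing time is conjectured to be polynomial in $L$ at all temperatures \cite{HF}. On nonamenable graphs the boundary is as large as the volume. There fast mixing was proved by Martinelli, Sinclair and Weitz \cite{MSW} for trees, and by Bianchi \cite{Bi} for a class of graphs with cycles at large $\beta$. The latter paper is our starting point. It leaves open both the Euclidean lattices and the temperatures which are not very low.

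In two dimensions the conjecture has been settled through a sequence of bounds: $\exp(L^{1/2+\eps})$ \cite{Ma} and $\exp(L^\eps)$ \cite{MT} for large $\beta$, then $L^{O(\log L)}$ \cite{LMST} and finally $L^{O(1)}$ \cite{GG} for all $\beta>\beta_c$. These works rely on the random walk description of the interface.

In three dimensions the zero-temperature dynamics is analyzed in \cite{CMST}, and Sugimine \cite{Su} obtained $\exp(O(L\log^2L))$ for large $\beta$. For general $\beta>\beta_c$ the bound in the literature is $\exp(O(L^2))$, which ignores the boundary condition (see the discussion in \cite{GS}). The obstacle is that no description of the interface is available. Even at large $\beta$, the scaling limit of tilted interfaces was found only recently \cite{LL}.

Here we prove the bound $\exp(L^\eps)$ on $\Z^3$, for every $\eps>0$ and every $\beta>\beta_c$. We do not reach the conjectured polynomial bound, and the argument does not cover $d\ge4$.

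Section 2 contains the definitions and the main result. In Section 3 we compare Gibbs measures at equilibrium. In Section 4 we show how to displace an interface at small cost, and in Section 5 we deduce the bound on the mixing time.

\section{The model: definitions and main result}

\subsection{Graph setting}
Points of $\R^3$ are written $x=(y,x_3)$ with $y\in\R^2$. A subset of $\R^3$ used as a set of sites is intersected with $\Z^3$. Let $Q_r(x)$ be the cube of center $x$ and $\ell^\infty$-radius $r$, and $Q_r=Q_r(0)$. For a set of sites $X$ we put $X^r=\bigcup_{x\in X}Q_r(x)$, and we denote by $\partial X$ its outer vertex boundary. Discs in $\R^2$ are centered at the origin unless stated otherwise.

\subsection{The Ising model below the critical temperature}
A \emph{Gibbs measure} on a finite set $V$ has weights proportional to $\exp(\beta\sum_{x\sim x'}\s_x\s_{x'})$, the spins outside $V$ being frozen. An external field $h$ adds $\sum_x h_x\s_x$ to the exponent, and is present only when we say so. We write $\mu_V^+$ for the $(+)$-boundary condition and $\mu^+$ for the plus phase on $\Z^3$. A \emph{weight} is a function $g\ge0$ with $\mu(g)>0$, and $\mu(\cdot\,|\,g)=\mu(g\,\cdot)/\mu(g)$.

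We use the FKG and GHS inequalities, the Edwards--Sokal coupling with the FK model, and the following results. They hold on $\Z^3$ for every $\beta>\beta_c$.

\begin{itemize}
\item[(A)] (Duminil-Copin, Goswami and Raoufi \cite{DGR}.) We have $\Cov_{\mu^+}(\s_x,\s_{x'})\le Ce^{-c|x-x'|}$. The FK measures on $Q_{2r}$ with any two boundary conditions are within total variation distance $Ce^{-cr}$ on $Q_r$.
\item[(B)] (Pisztora \cite{Pi}, Bodineau \cite{Bo}.) Under the infinite-volume FK measure, with probability at least $1-Ce^{-cr}$, the configuration in $Q_{10r}$ has exactly one component of diameter at least $r$, and this component meets $Q_r$. Moreover $\mu^+(\sum_{x\in Q_r}\s_x\le0)\le Ce^{-cr}$.
\end{itemize}

By GHS, every measure $\nu$ with $(+)$-boundary condition and nonnegative field satisfies
\begin{equation}\label{cov}
\Cov_\nu(\s_x,\s_{x'})\le Ce^{-c|x-x'|}.
\end{equation}
The measure $\mu^+_{Q_{2r}}$ is dominated on $Q_{2r}$ by $\mu^+$ with a field $12\beta$ on the faces of $Q_{2r}$. Concavity of the magnetization in this field and a monotone coupling give
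\begin{equation}\label{tv}
\|\mu^+_V-\mu^+\|_{{\rm TV\ on\ }Q_r}\le Ce^{-cr}\qquad\text{for all }V\supset Q_{2r}.
\end{equation}

\subsection{Glauber dynamics and mixing time}
In the heat-bath dynamics every unfrozen spin is resampled at rate one from its conditional law. We denote the Dirichlet form by $\cE$. The mixing time $\Tmix$ is the first time at which the total variation distance from equilibrium is at most $1/4$ for all initial configurations. All initial configurations, boundary conditions and fields can be coupled so that order is preserved.

\subsection{Main result}

\begin{theorem}\label{main}
Let $\beta>\beta_c(\Z^3)$ and $\eps>0$. For all $L\ge L_0(\beta,\eps)$ and every $\Lambda\subset Q_L$, the Glauber dynamics on $\Lambda$ with $(+)$-boundary condition and zero external field satisfies
\[
\Tmix\le\exp(L^\eps).
\]
\end{theorem}

The same bound follows for the inverse spectral gap.

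We describe the proof. A \emph{move} enlarges the region occupied by the plus phase by a bump, and its cost is the free energy that this requires. We construct moves of increasing width, all of cost $L^{O(\eps)}$, such that each can be covered by $L^{O(\eps)}$ copies of the previous one. Such a sequence excludes bottlenecks.

To go from one scale to the next, we build a cone which is $m$ times larger than the current bump. Its cost is of order $m^2$ and its volume of order $m^3$. A convex set which optimizes volume against cost therefore has caps of cost $1/m$ per unit volume. Some cap of unit height has radius at most of order $\sqrt m$, so it costs no more than the original bump. This balance is where we need $d=3$.

The argument requires interfaces to be fairly flat at the current scale, which is not known. We show that if flatness fails, the fluctuations themselves can be used to cut a bump into thinner and proportionally cheaper ones.

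Several tools are borrowed. The exchange of disagreement clusters goes back to \cite{vdB,CMR,Sh}. Lemma \ref{density} combines the minimal section argument (see \cite{BIV}) with De Giorgi's density estimate. The comparison of an interface with its own translates is modelled on Aubry--Mather theory \cite{CL}. Step 2 of Section 5 uses weak Poincar\'e inequalities along a monotone family of measures, as is done in \cite{GG}.

\subsection{Conventions}
From now on $\beta>\beta_c$ and $\eps\in(0,1/100)$ are fixed and $L$ is large. The constants $c,C>0$ depend only on $\beta$ and $\eps$. Put
\[
R=\lceil\log^4L\rceil,\quad \vartheta=\exp(\log^{2/3}L),\quad \lambda=L^{\eps^3},\quad m=L^\eps,\quad N=L^{10},\quad J=\lceil7/\eps\rceil .
\]
Every fixed power of $R$ is smaller than $\vartheta$, every fixed power of $\vartheta$ is smaller than $\lambda$, and $\lambda^{2J+2}\le m$. A quantity is \emph{negligible} if it is at most $e^{-cR}$. All regions have volume polynomial in $L$, so union bounds over sites preserve negligibility.

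We write $X\lesssim Y$ for $X\le\vartheta^CY$ or, for subsets of Euclidean space, for $X\subset\vartheta^CY$. The exponents $C$ in the conclusion of a lemma depend only on those in its hypotheses. The lemmas will be iterated a number of times which is bounded in terms of $\eps$.

\section{Equilibrium properties of the two phases}

\subsection{Pure sites}
Given two configurations $a,b$, open each edge $xx'$ with $a_x=a_{x'}\ne b_x=b_{x'}$ independently with probability $1-e^{-4\beta}$. The open components of $\{a\ne b\}$ are the \emph{clusters} of the pair. Each is either an $(a>b)$-cluster or a $(b>a)$-cluster.

Suppose that $a,b$ are independent Ising configurations whose couplings and fields agree at the sites of a cluster. Then exchanging $a$ and $b$ on this cluster does not change the joint probability of spins and edges. Indeed, a closed edge between two disagreement sites has weight $e^{-2\beta}$ whatever their signs, and an edge with exactly one disagreeing end has weight $1$. In particular, if $a$ and $b$ have the same law $\nu$, then
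\begin{equation}\label{conn}
\Cov_\nu(\s_x,\s_{x'})=2\,\PP(x\text{ and }x'\text{ are in the same cluster}).
\end{equation}

Let $\chi_x(a,b)$ be the probability that $x$ lies in an $(a>b)$-cluster reaching distance $R$ from $x$. It increases with $a$ and decreases with $b$. For a small constant $c_0$ define
\[
U_x^+=\Big\{\s:\ \sum_{x'\in Q_R(x)}\s_{x'}>0,\quad \int\chi_x(\xi,\s)\,\mu^+(d\xi)\le e^{-c_0R}\Big\}.
\]
Put $U_x^-=\{\s:-\s\in U_x^+\}$ and $U_X^\pm=\bigcap_{x\in X}U_x^\pm$. We say that $X$ is \emph{pure} when $U_X^+$ holds. The event $U_x^+$ is increasing, depends on the spins of $Q_R(x)$, holds when they are all plus, and is disjoint from $U_x^-$. We will use two properties.

\begin{itemize}
\item[(P1)] Under $\mu^+$ the event $U_x^+$ fails with negligible probability. This follows from (A), (B), \eqref{conn} and Markov's inequality.
\item[(P2)] Let $\s\in U_x^+$. Let $a$ be drawn from any Gibbs measure on $Q_{2R}(x)$, tilted by a decreasing weight. Then $\EE\chi_x(a,\s)$ is negligible. Indeed $a$ is dominated by $\mu^+_{Q_{2R}(x)}$, and \eqref{tv} applies. A field of size $R^{-3}$ is allowed, since it changes probabilities by a bounded factor.
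\end{itemize}

\subsection{A comparison principle}

\begin{lemma}\label{compare}
Let $\mu,\pi$ be Gibbs measures whose graphs and frozen spins coincide on $D^{4R}$. Let $T^{4R}\subset D$, and write the set of unfrozen sites of $\partial D$ as $B\cup B'$. Assume that no frozen site is within distance $3R$ of $T\cup B\cup B'$. Let $g$ be a weight which is increasing in the spins of $D^{4R}$ and vanishes off $U_B^+$. Let $f$ be a weight which is decreasing in these spins and vanishes off $U_{B'}^-$. Then every increasing event $\cI$ depending on the spins of $T$ satisfies
\[
\mu(\cI\,|\,g)\ge\tfrac12\,\pi(\cI\cap U_T^+\,|\,f).
\]
\end{lemma}

\begin{proof}
Replace $g$ and $f$ by their conditional expectations given the spins outside $T^{2R}$. The hypotheses are preserved. By FKG the left side can only decrease and the right side can only increase. So we may assume that $g$ and $f$ do not depend on the spins of $T^{2R}$.

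Draw $\s$ from $\mu(\cdot\,|\,g)$ and, independently, $b$ from $\pi(\cdot\,|\,f\one_{\cI\cap U_T^+})$. Form their clusters in $D^{4R}$. By (P2) and its spin-flipped version, the following hold up to negligible probability.
\begin{itemize}
\item No $(\s>b)$-cluster reaches distance $R$ from a site $x\in T$, because $b\in U_x^+$.
\item No $(b>\s)$-cluster reaches distance $R$ from a site $x\in B$, because $\s\in U_x^+$ and $f$ is decreasing.
\item No $(b>\s)$-cluster reaches distance $R$ from a site $x\in B'$, because $b\in U_x^-$ and $g$ is increasing.
\end{itemize}
Here each statement refers to the cluster of $x$. On this event all clusters meeting $T$ lie in $D$, and those with $\s>b$ lie in $T^R$. Exchange all of them, and call the result $(\s',b')$. Then $\s'=b$ on $T$, so $\s'\in\cI$. Also $g(\s')\ge g(\s)$ and $f(b')\ge f(b)$. The exchange is an involution which preserves the untilted joint law. Hence
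\[
\tfrac12\,\mu(g)\,\pi(f\one_{\cI\cap U_T^+})\le\mu(g\one_\cI)\,\pi(f).\qedhere
\]
\end{proof}

\subsection{Density estimates}

\begin{lemma}\label{density}
Let $R\le r\le R^{400}$ and $\rho=R^{25}r$. The following hold uniformly in the boundary condition, for Gibbs measures on $Q_{R^{600}}$ in (a) and (b).
\begin{itemize}
\item[(a)] Up to negligible probability, if $U_0^\mp$ fails then $U^\pm$ holds on some cube of radius $r$ inside $Q_\rho$.
\item[(b)] Let $r=R^{400}$. The following event has probability at most $e^{-r}$: $U^+$ holds on $Q_{r/2}$, and every cube of radius $10\rho$ inside $Q_{R^{100}\rho}$ contains a cube of radius $r/2$ on which $U^-$ holds.
\item[(c)] On $Q_{R^{30}}$ with field $R^{-3}$, the event $U_0^+$ fails with negligible probability.
\end{itemize}
\end{lemma}

\begin{proof}
Let $(\omega,\s)$ be the Edwards--Sokal pair. Call $x$ \emph{good} if:
\begin{itemize}
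\item[(G1)] the restriction of $\omega$ to $Q_{10R}(x)$ has exactly one component of diameter at least $R$, called the giant, and it meets $Q_R(x)$;
\item[(G2)] for both signs, resetting the spins of the giant to $\pm$ makes $U^\pm$ hold on $Q_R(x)$.
\end{itemize}
Otherwise $x$ is bad. The sign of a good site is that of its giant. Good sites within distance $R$ have connected giants, and so have the same sign.

\smallskip
\emph{Boundary conditions of one sign.} Suppose that the boundary condition, apart from free portions, has only one sign. Then $\omega$ has an FK law. For $j$ points of $R\Z^3$ whose cubes of radius $20R$ lie in the system, we claim that
\begin{equation}\label{bad}
\PP(\text{all }j\text{ points are bad})\le e^{-cRj}.
\end{equation}
Given $\omega$ satisfying (G1), condition (G2) depends only on the fair signs of components inside $Q_{3R}(x)$. Under $\mu^+$, if the giant is not part of the infinite cluster, then $U_x^+$ fails with conditional probability at least $1/2$. Thus, by (B), (P1) and symmetry, $x$ is bad with negligible probability.

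Consider the event that (G1) fails or that (G2) has conditional failure probability above $e^{-c'R}$. It depends on $\omega$ in $Q_{10R}(x)$, and it is negligible for small $c'$. By (A) it remains negligible under any boundary condition on $Q_{20R}(x)$. Selecting $cj$ points at mutual distance above $40R$ gives \eqref{bad}.

If the boundary sign is plus, a field $R^{-3}$ is allowed in \eqref{bad}. Represent it by a ghost vertex, and note that the field inside $Q_{20R}(x)$ changes probabilities by a bounded factor.

\smallskip
\emph{General boundary conditions.} Rescale $R\Z^3$ to $\Z^3$. Let $Y^\pm$ be the set of points which are bad, or good with sign $\pm$. Let $\Delta_k$ denote concentric rescaled cubes of radius $k$, staying at distance $30$ from the boundary. For $s\ge0$, with probability at least $1-e^{-cR(1+s)}$, for all centers, all $k$ and both signs,
\begin{equation}\label{section}
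\#\{\text{bad points of }\Delta_{k-30}\}\le R^3\,|Y^\pm\cap(\Delta_k\setminus\Delta_{k-1})|+s .
\end{equation}
To see this, fix the $n$ points of $Y^+$ in $\Delta_k\setminus\Delta_{k-1}$, and $j>R^3n+s$ bad points in $\Delta_{k-30}$. An open path from a plus boundary site can enter the region of $\Delta_k$ only through the cubes $Q_R(x)$ of these $n$ points. Close all edges touching those cubes, which costs a factor $e^{CR^3n}$. The open cluster of the plus boundary now avoids the region, and the $j$ points are still bad. Conditionally on this cluster, \eqref{bad} applies. The sum of $L^{C(n+j)}e^{CR^3n-cRj}$ over $n$ and $j$ gives the claim, and the other sign is symmetric. In the presence of the field, the argument applies to $Y^-$.

We draw two deterministic consequences of \eqref{section}. A point of $Y^\pm$ adjacent to the complement of $Y^\pm$ is bad. So the isoperimetric inequality gives, for $v_k=|Y^\pm\cap\Delta_k|$,
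\[
v_{k-30}^{2/3}\le CR^3(v_k-v_{k-31})+Cs .
\]
Therefore
\begin{equation}\label{growth}
v_{k_0}\ge\max(1,Cs^{3/2})\quad\Longrightarrow\quad v_k\ge c\,(k-k_0)^3R^{-9}\quad\text{for }k\ge k_0.
\end{equation}
Next, suppose that $\Delta_k$ is tiled by cubes of side $\ell$, in each of which $Y^\mp$ has density at least $\eta$. In a tile, the relative isoperimetric inequality bounds $\min(|Y^+|,|Y^-|)$ by $C\ell$ times the number of bad points. Summing over tiles,
\begin{equation}\label{tiles}
\eta\,v_k\le C\ell\,(R^3k^2+s).
\end{equation}
This contradicts \eqref{growth} when $k\ge2k_0$, $s\le k^2$ and $k\ge C\ell R^{12}/\eta$.

(a) Take $s=0$. If $U_0^\mp$ fails then $0\in Y^\pm$. If the required cube does not exist, every rescaled cube of radius $\lceil r/R\rceil$ in the region meets $Y^\mp$. By \eqref{growth} we can take $\ell$ of order $r/R$ and $\eta=cR^{-9}$. This is contradictory for $k=C\ell R^{21}$.

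(b) Take $s=r$ and $k_0=r/R$. On the event in question $v_{k_0}\ge c(r/R)^3$, and we can take $\ell$ of order $\rho/R$ and $\eta=cR^{-75}$. This is contradictory for $k=C\ell R^{87}$.

(c) Take $s=0$ and $k=\lfloor R^{29}/2\rfloor$. If $U_0^+$ fails, then $\Delta_k$ contains at least $cR^{78}$ good minus points and at most $CR^{61}$ bad ones. The giants of the points of $\Delta_k$ satisfying (G1) then belong to at most $CR^{61}$ components of $\omega$. This stays true after closing all boundary edges, which costs $e^{CR^{60}}$. Given the resulting $\omega$, a component of size $v$ is minus with probability at most $e^{-2v/R^3}$, independently of the others. The probability is thus at most $\exp(CR^{61}-cR^{75})$.
\end{proof}

\section{Displacing an interface at small cost}

\subsection{Moves}

\begin{definition}
Let $T,B,W\subset\Z^3$ be finite sets, called target, base and window. The triple $(T,B,W)$ is a \emph{move of cost $s$} if
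\[
\mu(U_T^+\,|\,g)\ge e^{-s}
\]
for every Gibbs measure $\mu$ on a set containing $W$, and every weight $g$ which is increasing in the spins of $W$ and vanishes off $U_B^+$.
\end{definition}

Moves can be translated, and their bases and windows can be enlarged. A nonnegative field can be absorbed into $g$. The image of a move under $(x,\s)\mapsto(-x,-\s)$ is called a \emph{lowering move}; it produces $U^-$.

Moves $(T_i,B_i,W_i)$ \emph{cover $X$ from $B$} if $B_i\subset B\cup T_1\cup\dots\cup T_{i-1}$ for all $i$, and $X\subset B\cup\bigcup_iT_i$. In that case $(X,B,\bigcup_iW_i)$ is a move whose cost is the sum of the costs.

For a slope $p\in\R^2$ with $|p|\le2$, put $\zeta_p(x)=x_3-p\cdot y$. A \emph{cell} is a set
\[
K(p,E,t)=\{x:\ y\in E,\ |\zeta_p(x)|\le t\},
\]
where $t\ge m^7$ and $E$ is a symmetric convex body containing the disc of radius $m^7$. Rounding to the lattice and taking $R$-neighborhoods are thus harmless on the scale of a cell. A move has \emph{shape} $K=K(p,E,t)$ if for some $A\lesssim1$, called its \emph{aspect},
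\[
K/A\subset T,\qquad B\cup W\subset AK,\qquad B\subset\{\zeta_p\le0\}.
\]

\begin{lemma}\label{stack}
Let a move have shape $K=K(p,E,t)$ and aspect $A$. Let $K'=K(q,E',t')$, where $t\le t'$, $E/t\subset E'/t'$, and $|(q-p)\cdot y|\le t/(4A^2)$ on $E$. Then $\lesssim|K'|/|K|$ translates of the move cover $K'$, and together they form a move of shape $K'$.
\end{lemma}

\begin{proof}
After a downward shift by $t/(2A)$, the move has shape $K(q,E,t)$. So we may assume $q=p$. Suppose that the region $\{y\in Y+2AE,\ z-2At\le\zeta_p\le z\}$ is pure. Then translates centered just below level $z$ cover $\{y\in Y,\ z\le\zeta_p\le z+t/(2A)\}$. Start from $z=0$ and repeat this $\lceil2At'/t\rceil$ times. The total horizontal loss is $\lesssim(t'/t)E\subset E'$, and each layer uses $\lesssim|E'|/|E|$ translates.
\end{proof}

\subsection{Tilted slabs}
Fix a slope $p$ and round it to $N^{-1}\Z^2$. This changes $\zeta=\zeta_p$ by at most $1$ on $Q_N$, and we keep the same notation. The function $\zeta$ is well defined on the quotient of $\Z^3$ by the vectors $(N,0,Np_1)$ and $(0,N,Np_2)$. On this graph let $\pi$ be the Gibbs measure on $\{0<\zeta<H\}$, with plus spins below and minus spins above. Let $\cG$ be the event that $U^+$ holds on $\{N\le\zeta\le2N\}$ and $U^-$ holds on $\{H-2N\le\zeta\le H-N\}$.

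\begin{lemma}
There is $H\in[12N,N^4]$ such that $\pi(\cG)\ge1/10$.
\end{lemma}

\begin{proof}
Let $\phi_H$ be the FK measure of the slab with all boundary sites wired. Let $d(H)$ be the $\phi_H$-probability that no open path joins the two walls. Then $e^{-CN^2}\le d(H)\le1$. Hence $d(H-6N)\ge d(H)/2$ for some multiple $H$ of $6N$ in the stated range.

By comparison of boundary conditions, the sets $\{\zeta\le3N\}$ and $\{\zeta\ge H-3N\}$ are disconnected with $\phi_H$-probability at least $d(H-6N)$. In the Edwards--Sokal coupling of $\pi$, they are therefore disconnected with probability at least $1/2$. Condition on this event and on the open cluster of one of the two sets. Then \eqref{bad} applies inside the other set. So all sites of both layers in the definition of $\cG$ are good, up to negligible probability. Each layer has a single giant. The two giants are distinct, and they have the required signs with probability at least $1/4$.
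\end{proof}

Fix such an $H$. For $u\in Q_{N/100}$, a \emph{violation of $u$} is a pair $x,x+u\in\{N\le\zeta\le H-N\}$ such that $U_x^+$ holds and $U^+_{x+u}$ fails. Put
\[
\psi(u)=\pi(\cG\text{ holds and there is a violation of }u).
\]
All vectors $u$ used below have length at most $L^8$. On $\cG$, the sites of a violation have heights in $[1.9N,H-1.9N]$. Following the progression $x,x+u,x+2u,\dots$ from one layer of $\cG$ to the other shows that
\begin{equation}\label{up}
\psi(u)\ge1/10\qquad\text{if }\zeta(u)>0 .
\end{equation}
If $\zeta(u),\zeta(v)\le0$, then $\psi(u+v)\le\psi(u)+\psi(v)$. Consequently, for a symmetric convex body $P\supset Q_2$ and a positive integer $n$,
\begin{equation}\label{scale}
\psi\le\psi_0<1/10\ \text{ on }a+P\quad\Longrightarrow\quad\psi\le n\psi_0\ \text{ on }n(a+P/2).
\end{equation}

\begin{definition}
The slope $p$ is \emph{clean} on the cell $K=K(p,F,t)$ if there are $A\lesssim1$ and a site $a\in AK$ such that $\psi\le\exp(-\log^2L+C\log^{3/2}L)$ on $a+K/A$.
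\end{definition}

By \eqref{scale}, a slope which is clean on $K$ is clean on $nK$ for integers $n\le m$. In the next lemma, a translate of $\pi$ is understood to have its walls at distance at least $N/10$ from $Q_{N/10}$. This holds whenever a site within distance $N/50$ of a violation occurring on $\cG$ is moved to the origin.

\begin{lemma}\label{meet}
Let $X_0,\dots,X_n\subset Q_{N/20}$. Suppose that for each $i\ge1$ some translate $\pi_i$ of $\pi$ gives probability at least $e^{-R}$ to $U^+_{X_0^{20R}}\cap U^-_{X_i^{20R}}$. Then one of the $\pi_i$ gives probability at least $e^{-2R(n+1)}$ to $U^+_{X_0}\cap\bigcap_{i\ge1}U^-_{X_i}$.
\end{lemma}

\begin{proof}
Let $\pi_1$ have the lowest walls. We start from $\pi_1(U_{X_0}^+)\ge e^{-R}$ and impose the events $U^-_{X_i}$ one at a time.

Let $\nu$ be the Gibbs measure between the lower wall of $\pi_1$ and the upper wall of $\pi_i$. Then $\pi_1$ is $\nu$ with some spins conditioned to be minus, and $\pi_i$ is $\nu$ with some spins conditioned to be plus. Apply the spin-flipped Lemma \ref{compare} with both measures equal to $\nu$. Let $D$ consist of the unfrozen sites outside $X_0^{6R}$, and take $B=\emptyset$, $T=X_i^R$ and $\cI=U^-_{X_i}$. We have $T^{4R}\subset D$, because $X_0^{20R}$ and $X_i^{20R}$ must be disjoint.

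The weight $g$ imposes the minus conditioning, $U_{X_0}^+$, and the earlier events $U_{X_j}^-$. It is decreasing on $D^{4R}$. The weight $f$ imposes the plus conditioning and $U_{B'}^+$. We find that $U_{X_i}^-$ has conditional probability at least $e^{-R}/2$.
\end{proof}

\begin{lemma}\label{start}
Every slope $p$ is clean on $K(p,E,m^8)$, where $E$ is the disc of radius $m^8$.
\end{lemma}

\begin{proof}
Let $r=R^{400}$ and $\rho=R^{25}r$. By \eqref{scale} it suffices to find $v\in\rho\Z^3\cap Q_{R^{100}\rho}$ such that $\psi\le e^{-\log^2L}$ on $Q_\rho(v)$.

Suppose that each of these cubes contains some $u$ with $\psi(u)>e^{-\log^2L}$. Apply Lemma \ref{density}(a) at both sites of a violation of $u$. It gives cubes of radius $r$ on which $U^+$ and $U^-$ hold, respectively. Fix their positions, at a polynomial loss in probability, and translate the first to $Q_r$. The second is then centered within distance $3\rho$ of $v$. By Lemma \ref{meet}, the event of Lemma \ref{density}(b) has probability at least $\exp(-CR^{301})$ under a translate of $\pi$. This exceeds $e^{-r}$, a contradiction.
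\end{proof}

The following lemma turns violations into moves.

\begin{lemma}\label{basic}
Let $P\supset Q_m$ be a symmetric convex body and $a$ a site. Suppose that $\psi\le\psi_0$ on $a+P$, where $\psi_0\ge e^{-\log^2L}$. Let $D\supset P$ and $\partial D=B\cup B'$. Assume that $B'$ is nonempty and covered by $n$ translates of $P/4$, and that
\[
\psi(w+2a)>N^4\psi_0\qquad\text{for all }w\in B'.
\]
Then $(P/2,B,D^{4R})$ is a move of cost $2R(n+2)$.
\end{lemma}

\begin{proof}
Fix $w\in B'$. With probability at least $\psi_0$ the following all occur: $\cG$ holds, there is a violation $(x,x+w+2a)$, no vector of $a+P$ is violated, and the conclusion of Lemma \ref{density}(a) with $r=R$ holds at all sites of $\{N\le\zeta\le H-N\}$. Then $U^+$ holds on $x+a+P$, and it fails at every site of $x+a+w+P$. Hence $U^-$ holds on $x+a+w+\frac9{10}P$. Fix $x$ and translate $x+a$ to the origin.

Now cover $B'$ by $n$ sets $w+P/2$ with $w\in B'$. By Lemma \ref{meet}, some translate of $\pi$ gives probability at least $e^{-2R(n+1)}$ to $U^+_{3P/4}\cap U^-_{B'}$. Apply Lemma \ref{compare} with $T=3P/4$, $\cI=U^+_{P/2}$ and $f=\one_{U^-_{B'}}$.
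\end{proof}

Suppose that $p$ is clean on $K=K(p,F,t)$ with constant $A$. By \eqref{up}, Lemma \ref{basic} then applies to any $P\subset K/A$ and any $B'\subset\{\zeta_p>3At\}$. We call the resulting moves \emph{flat}. Their cost is $\lesssim n$.

\subsection{The sequence of moves}

\begin{proposition}\label{chain}
For $0\le k\le J$ there are cells $K_k=K(p_k,E_k,t_k)$ and moves $(T_k,B_k,W_k)$ of shape $K_k$ with the following properties.
\begin{itemize}
\item[(i)] The $k$-th move has cost $\lesssim m^{24}\lambda^{2k}$, and $W_0\subset Q_{m^9}$.
\item[(ii)] For $k\ge1$, the set $W_k^1$ is covered from $B_k$ by at most $m^2$ translates of the $(k-1)$-th move. Their bases and windows are $\lesssim K_k$.
\item[(iii)] We have $t_k\ge m^8$ and $|p_k|\le k/J$. The set $E_k$ contains the discs of radii $t_k$ and $m^{8+k/7}$, and lies in the disc of radius $m^{8+k}$.
\item[(iv)] There is $\kappa\gtrsim1$ such that every $q$ with $|(q-p_k)\cdot y|\le\kappa t_k$ on $E_k$ is clean on a cell $K(q,F_q,t_k)$ with $\lambda^{-2k}E_k\subset F_q\lesssim E_k$.
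\end{itemize}
\end{proposition}

The proof uses two lemmas, which are proved in the next two subsections. The \emph{normalized coordinates} of a cell $K(p,E,t)$ are $z=\zeta_p/t$ and linear coordinates $y$ in which $E$ lies between the discs of radii $1$ and $2$. In these coordinates $p$ becomes the zero slope.

\begin{lemma}[Dilation]\label{dilate}
Let a move have shape $K(p,E,t)$ and cost $s\ge m^{24}$, where $E$ contains the disc of radius $t\ge m^8$. Measure slopes in normalized coordinates. Suppose that every $q$ with $|q|\le\kappa$ is clean on a cell $K(q,F_q,t)$ with $F_q\supset E/m$. Here $\kappa\gtrsim1$ is small enough in terms of the aspect and the cleanliness constants. Then there is a move of shape $K(q,E',t)$ with
\[
|q|\le\kappa/10,\qquad E\subset E'\lesssim\sqrt m\,E,\qquad\text{cost}\lesssim\frac{s}{m}\,\frac{|E'|}{|E|}.
\]
\end{lemma}

\begin{lemma}[Thinning]\label{thin}
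Let a move have shape $K(q,G,t)$ and cost $s$. Let $q$ be clean on $K(q,F_0,t)$, where $F_0\subset G$. Then there is $F$ with $F_0\subset F\lesssim G$ such that:
\begin{itemize}
\item[(a)] $q$ is clean on $K(q,F,t)$;
\item[(b)] for $1\le b\le m$ and $G'=G\cap bF$, there is a move of shape $K(q,G',t)$ and cost $\lesssim s|G'|/|G|+b^2$.
\end{itemize}
\end{lemma}

\begin{proof}[Proof of Proposition \ref{chain}]
Let $p_0=0$ and $t_0=m^8$, and let $E_0$ be the disc of radius $m^8$. By FKG and finite energy, $(K_0,\emptyset,K_0^R)$ is a move of cost $Cm^{24}$. Property (iv) for $k=0$ is Lemma \ref{start}.

Suppose that $K_k=K(p,E,t)$ has been constructed, and use its normalized coordinates. Choose $\kappa\gtrsim1$, with $\kappa\le1/(2J)$, so small that (iv), Lemma \ref{stack} and Lemma \ref{dilate} apply to all slopes $|q|\le\kappa$. Put $s=m^{24}\lambda^{2k}$. Call a pair $(q,G)$ \emph{available} if $G\supset\lambda E$ and there is a move of shape $K(q,G,t)$ and cost $\lesssim s|G|/(m|E|)$. Lemmas \ref{dilate} and \ref{stack} give an available pair $(q_0,G_0)$ with $|q_0|\le\kappa/10$ and $G_0\lesssim\lambda\sqrt m\,E$.

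Let $(q_i,G_i)$ be available. By Lemma \ref{stack} there is $\kappa_i\gtrsim1$, $\kappa_i\le1$, such that $(q,G_i)$ is available whenever $|(q-q_i)\cdot y|\le\kappa_i$ on $G_i$. These slopes satisfy $|q-q_i|\le1/\lambda$. So during a bounded number of steps they remain in $\{|q|\le\kappa\}$. For each of them apply Lemma \ref{thin} with $F_0=F_q$, and call the result $F(q)$. Put $b=\lambda^{2k+1}$.

If $G_i\subset\lambda bF(q)$ for all these slopes, we stop. Otherwise let $q_{i+1}$ be a slope for which the inclusion fails, and put $G_{i+1}=G_i\cap bF(q_{i+1})$. This set contains $\lambda E$. The new pair is available by Lemma \ref{thin}(b), since $b^2\le s/m$. As $G_i\not\subset\lambda G_{i+1}$, we have $|G_{i+1}|\le C|G_i|/\lambda$. The procedure therefore stops within $2/\eps^2$ steps, at a pair $(q,G)$.

Put $n=\lceil(m|E|/|G|)^{1/3}\rceil$ and $K_{k+1}=nK(q,G,t)$. Then $|K_{k+1}|/|K_k|\lesssim m\lambda^2$. Lemma \ref{stack} gives a move of shape $K_{k+1}$ and cost $\lesssim s\lambda^2$, which is (i). Lemma \ref{stack}, now applied to the $k$-th move, covers $W_{k+1}^1$ by $\lesssim m\lambda^2$ translates. We add the base of this covering to $B_{k+1}$, and obtain (ii). The stopping rule and \eqref{scale} give (iv).

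Finally let $r\ge\lambda$ be the inradius of $G$. Then $|G|\lesssim r\lambda\sqrt m$, so that
\[
nr\gtrsim(r^2\sqrt m/\lambda)^{1/3}\ge m^{1/6}.
\]
Hence $m^{1/7}E\subset nG\subset mE$. Also $nG\supset nE$, and in the original coordinates $|p_{k+1}-p_k|\le2\kappa$. This gives (iii).
\end{proof}

In the next two proofs, $\pi$ is the Gibbs measure on a region $\Omega$ with $(-)$-boundary condition. We regard it as a Gibbs measure on a larger cube, tilted by the decreasing weight $\one\{\s=-\text{ off }\Omega\}$. The windows of lowering moves may then leave $\Omega$, and $U^-$ holds automatically outside $\Omega^R$.

\subsection{Proof of Lemma \ref{dilate}}
We work in normalized coordinates. Let $A\lesssim1$ exceed the aspect of the move and three times the cleanliness constants, and assume $\kappa\le10^{-3}A^{-3}$. Let $\Omega=\{|y|\le4m,\ |z|\le2m\}$.

We use flat moves in which $P$ is the ball of radius $m^{-2}$ and $D\subset2\Omega$. Such a move, centered at $x$, has target $x+P/2$ and cost $\lesssim m^9$. Its base is the part of $\partial D$ lying at most $A$ above the plane of slope $q$ through $x$. Since $Cm^9$ targets cover $\Omega$, all the flat moves used below have total cost $\lesssim m^{18}$.

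\smallskip
\emph{A cone has a cost of surface order.} For a function $\varphi$ on the disc $\{|y|\le3m\}$ put
\[
S_\varphi=\{|y|\le3m,\ -m\le z\le\varphi(y)\},\qquad\Phi(\varphi)=-\log\pi(U^+_{S_\varphi}).
\]
Let $\varphi_1(y)=\kappa(m-|y|)$ and $\varphi_0=\min(\varphi_1,0)$. We claim that
\begin{equation}\label{cone}
\Phi(\varphi_1)-\Phi(\varphi_0)\lesssim m^2s .
\end{equation}
Put $r_i=m-(i-1)/(2\kappa)$ and $X_i=\{|y|\le r_i,\ -m\le z\le i\}$. Then $X_{-1}\subset S_{\varphi_0}$. The sets $X_i$ with $1\le i\le\kappa m+1$ cover $S_{\varphi_1}\setminus S_{\varphi_0}$.

Suppose that $X_i$ is pure, and let
\[
D=\{|y|<r_i-1/(4\kappa),\ i-1<z<i+A+2\}.
\]
As in Lemma \ref{stack}, $\lesssim m$ translates of the given move cover the lateral boundary of $D$ from $X_i$. Flat moves of slope zero in $D$ then cover $X_{i+1}$. Summing over $i$ proves \eqref{cone}.

\smallskip
\emph{A cheap cap.} By \eqref{cone} there is $h\lesssim s/m$ with
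\[
h\int(\varphi_1-\varphi_0)\ge2\big(\Phi(\varphi_1)-\Phi(\varphi_0)\big)+2 .
\]
Consider the concave $\kappa$-Lipschitz functions between $\varphi_0$ and $\varphi_1$. Among them choose $\varphi$ which maximizes $h\int\varphi-\Phi(\varphi)$ up to an error $1$. Since $\Phi(\varphi)\ge\Phi(\varphi_0)$, we have $\int(\varphi-\varphi_0)\ge\frac12\int(\varphi_1-\varphi_0)$. Hence $\max\varphi\ge\kappa m/6$.

Put $\gamma=\kappa/(200m)$, and let $y_0$ maximize $\varphi(y)+\gamma|y|^2$. Then $\varphi(y_0)\ge\kappa m/10$, so $|y_0|\le0.9m$. Moreover
\[
\varphi(y)\le\ell(y)-\gamma|y-y_0|^2,\qquad\text{where }\ \ell(y)=\varphi(y_0)-2\gamma\,y_0\cdot(y-y_0).
\]
The slope $q$ of $\ell$ satisfies $|q|\le\kappa/10$. The convex sets $Y_u=\{\varphi\ge\ell-u\}$ lie within distance $\sqrt{u/\gamma}$ of $y_0$, and $Y_u-y_0\subset u(Y_1-y_0)$ for $u\ge1$. The set $Y_1$ contains all points within distance $1/(2\kappa)$ of $y_0$. By John's theorem there is a centered ellipse $E'$ with $y_1+E'\subset Y_1\subset y_1+2E'$. Thus $E\subset E'\lesssim\sqrt m\,E$.

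The function $\varphi'=\min(\varphi,\ell-6)$ differs from $\varphi$ only on $Y_6$, where $\varphi>6$, and it differs by at most $6$. So $\varphi'$ is a competitor, and
\begin{equation}\label{cap}
\Phi(\varphi)-\Phi(\varphi')\le6h|Y_6|+1\lesssim s|E'|/m .
\end{equation}

\smallskip
\emph{A ceiling.} Define
\[
T=\{y\in y_1+E',\ |z-\ell(y)+3|\le1\},\qquad D=\{\ell(y)-5<z<\varphi(y)+A+2\}.
\]
Then $T^R\subset S_\varphi$ and $T^{5R}\subset D$, and $D$ projects into $Y_{A+7}$. Write $\partial D=B\cup B'$, with $z\le\ell-5$ on $B$ and $z\ge\varphi+A+2$ on $B'$.

For $x\in B'$, let $\ell_x\ge\varphi$ be a supporting plane of $\varphi$ at the projection of $x$. Its slope is at most $\kappa$. Consider the flat lowering move with this slope, centered at $x$, with domain $2\Omega\cap\{z>\ell_x+1\}$. Its base lies outside $\Omega^R$, and its window avoids $S_\varphi^R$. Covering $B'$ by such moves gives
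\[
-\log\pi(U_{B'}^-\,|\,U^+_{S_\varphi})\lesssim m^{18}.
\]
Let $f$ be the indicator of $U^+_{S_{\varphi'}}\cap U_{B'}^-$. It is decreasing on $D^{4R}$, because $S_{\varphi'}\subset\{z\le\ell-6\}$. By \eqref{cap},
\[
-\log\pi(U^+_{T^R}\,|\,f)\le-\log\frac{\pi(U^+_{S_\varphi}\cap U^-_{B'})}{\pi(U^+_{S_{\varphi'}})}\lesssim s|E'|/m .
\]
Apply Lemma \ref{compare} to the set $T^R$ and the event $U_T^+$. It shows that $(T,B,D^{4R})$ is a move of the required cost. Once $T$ is centered at the origin, this move has shape $K(q,E',t)$.\qed

\subsection{Proof of Lemma \ref{thin}}

\emph{A narrow move.} Let $\hat G\supset G$ be a symmetric convex body, to be chosen later. No constant in this part depends on it. Put $K=K(q,F_0,t)$. By cleanliness and \eqref{scale}, there are a site $v$ and $A_0\lesssim1$ such that
\[
[1,100]\,v+K\subset A_0K,\qquad\psi\le\psi_0\ \text{ on }[1,100]\,v+K,
\]
where $\psi_0=\exp(-\log^2L+C\log^{3/2}L)$. For $j\ge0$ put $Z_j=100^jA_0K(q,\hat G,t)$. Let $\Sigma_j$ be the connected component of $v$ in
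\[
\{u\in Z_j:\ \psi(u)\le N^{5j}\psi_0\}.
\]
It contains $v+K/2$ and $80v$.

Choose $w_1,w_2,w_3\in\Sigma_j-v$ with maximal determinant, and let $P_j=\{\sum s_iw_i:|s_i|\le1\}$. By Cramer's rule $\Sigma_j-v\subset P_j$. Hence $K/4\subset P_j\subset3P_{j+1}$, and $P_j\subset6Z_j$. The volumes $|P_j|$ increase with $j$ and are polynomially bounded. So there is $j\le\sqrt{\log L}$ with $|P_{j+1}|\le\vartheta|P_j|$. For this $j$ we have $P_{j+1}\lesssim P_j$ and $100^j\lesssim1$. Put $F=4\{y:(y,q\cdot y)\in P_j\}$. Then
\[
F_0\subset F\lesssim\hat G,\qquad K(q,F,t)/8\subset P_j\lesssim K(q,F,t).
\]

Put $a=40v+6(w_1+w_2+w_3)$. We claim that every site of $a+P_j$ is a sum of $40$ elements of $\Sigma_j$. Let $\gamma_i:[0,1]\to P_j$ interpolate a lattice path from $0$ to $w_i$ in $\Sigma_j-v$. Extend it by $\gamma_i(\tau+1)=\gamma_i(\tau)+w_i$. In the basis $(w_i)$, the map $(\tau_i)\mapsto\sum\gamma_i(\tau_i)$ is within $\ell^\infty$-distance $4$ of the identity. By Brouwer's theorem, every point of $[5,7]^3$ is the image of a point of $[1,11]^3$. Such a point is a sum of at most $33$ vectors $w_i$ and three points of the paths. If it is a site, rounding these three points leaves an error in $Q_3\subset K/2$. This writes it as a sum of at most $37$ elements of $\Sigma_j-v$. Padding with zeros proves the claim.

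Thus $\psi\le40N^{5j}\psi_0$ on $a+P_j$, which gives (a). The $80$-fold sumset of $\Sigma_j$ is connected and contains $80v$. It lies in $80Z_j$, and $\psi\le80N^{5j}\psi_0$ on it. It is therefore contained in $\Sigma_{j+1}$. In particular $2a+P_j\subset\Sigma_{j+1}$.

Apply Lemma \ref{basic} with
\[
P=P_j,\qquad D=\Sigma_{j+1}-2a,\qquad B'=\partial D\cap(Z_{j+1}-2a).
\]
On $B'$ we have $\psi(w+2a)>N^{5j+5}\psi_0$, by the definition of $\Sigma_{j+1}$. Since $D\lesssim P_j$, the cost is $\lesssim1$. By \eqref{up} the set $\Sigma_{j+1}$ does not reach the top of $Z_{j+1}$, and we know that $2a\in80Z_j$. So we obtain a move, which we call narrow, that has shape $K(q,F,t)$ except for its base. The base is only known to lie in
\[
\{\zeta_q\le0\}\cup\{y\notin20\hat G\}.
\]

\smallskip
\emph{Cutting a plateau into pieces.} Let $A\lesssim1$, $A\ge100$, exceed the aspects of the given move and of the narrow one, and satisfy $F\subset A\hat G$. We now set $\hat G=A^4G$. Write $z=\zeta_q/t$, and put
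\[
\Omega=\{y\in\hat G,\ |z|\le10A\},\qquad S=\{y\in\hat G/2,\ -9A\le z\le-3A\}.
\]
As in Lemma \ref{stack}, $\lesssim1$ translates of the given move, with windows in $\Omega$, cover the plateau $\{y\in3G,\ |z|\le2\}$ from $S$.

Take a maximal family $y_1,\dots,y_n\in G$ whose differences lie outside $A^5bF$. The sets $y_i+2A^5G'$ cover $G$, so $n\gtrsim|G|/|G'|$. Let $T_i$ be the translate of $K(q,G',t)$ centered at $y=y_i$, $z=0$. Put $S_i=S\cup T_1^R\cup\dots\cup T_i^R$. All the $T_i^R$ lie in the plateau. By telescoping, there is an index $i$ such that
\begin{equation}\label{piece}
-\log\pi(U_{S_i}^+\,|\,U^+_{S_{i-1}})\lesssim s/n .
\end{equation}

Now let
\[
D=\Omega^{2R}\cap\{y\in y_i+A^4bF,\ z>-2\},\qquad B=\partial D\cap\{z\le-2\},\qquad B'=\partial D\setminus B .
\]
The part of $B'$ inside $\Omega^R$ is a vertical wall over the boundary of $y_i+A^4bF$. We cover it by narrow lowering moves, descending from the top of $\Omega$ in layers of height $1/(2A)$ as in Lemma \ref{stack}.

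Only translates for which the copy of $K(q,F,t)/A$ meets $\Omega^R$ are needed. Their centers project into $3\hat G$, so the exceptional parts of their bases lie outside $\Omega^R$, where $U^-$ holds. There are $\lesssim b^2$ of them. Their windows stay above $z=-3A+1$ and within $50A^3F$ of the wall, so they avoid $S_i^R$. Hence
\[
-\log\pi(U_{B'}^-\,|\,U_{S_i}^+)\lesssim b^2 .
\]
The indicator $f$ of $U^+_{S_{i-1}}\cap U_{B'}^-$ is decreasing on $D^{4R}$. By \eqref{piece}, we have $-\log\pi(U^+_{T_i^R}\,|\,f)\lesssim s/n+b^2$. Lemma \ref{compare} shows that $(T_i,B,D^{4R})$ is a move of the required cost. Since $D$ projects into $y_i+3A^4G'$, after centering it has shape $K(q,G',t)$.\qed

\section{From cheap moves to the mixing time}

\subsection{Plan of the proof}
Put $\Lambda'=Q_{2N}$ and $\pi_0=\mu^+_{\Lambda'}$. In this section $\mu$ is the measure on $\Lambda'$ with $(+)$-boundary condition and field $R^{-3}$ on $\Lambda'\setminus Q_L$. The dynamics of Theorem \ref{main} dominates on $\Lambda$ the dynamics of $\mu$.

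In Step 1 we show that the dynamics of $\mu$ cannot be trapped below the plus phase. In Step 2 we show that equilibrium in $\Lambda$ is reached quickly from the plus phase.

\subsection{Step 1: Absence of bottlenecks}
For an event $\cD$, let $\partial\cD$ be the set of configurations which leave $\cD$ after some single spin flip.

\begin{proposition}\label{noneck}
Let $\cD_0$ be a decreasing event depending on the spins of $Q_L$, with $\pi_0(\cD_0)\le1/2$. Then every decreasing event $\cD\subset\cD_0$ satisfies
\[
\mu(\partial\cD)\ge\exp(-m^{130})\,\mu(\cD).
\]
\end{proposition}

Suppose that $\cD$ violates this inequality. Let $\cA$ be its complement, and let $\Pi_W$ be the $\mu$-conditional expectation given the spins outside $W$. We identify events with their indicators. A quantity is \emph{tiny} if it is at most $\exp(-cm^{40})\mu(\cD)$. By finite energy, if $W$ has diameter at most $3m^{40}$, then
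\begin{equation}\label{brute}
\mu(0<\Pi_W\cD<1)\le\exp(Cm^{120})\,\mu(\partial\cD),
\end{equation}
which is tiny. Call a pair $(B,W)$ \emph{stable} if $\mu(\cD\,U_B^+\,\Pi_W\cA)$ is tiny. All sets of sites in this step lie in $Q_N$.

\begin{lemma}\label{noise}
Every pair $(W^1,W)$ is stable.
\end{lemma}

\begin{proof}
Let $\s$ have law $\mu$, and let $\s'$ be obtained by resampling it in $W$. Let $\xi$ be an independent sample of $\mu$. Form the clusters of $(\s,\xi)$ and of $(\s',\xi)$ with the same edge variables.

Let $\cX$ be the set of $\s'$ for which, with probability above $1/4$, some $(\s'>\xi)$-cluster has diameter at least $m^{40}$. This set is increasing. By \eqref{cov} and \eqref{conn}, $\mu(\cX)\le\exp(-cm^{40})$. By FKG, $\PP(\s\in\cD,\s'\in\cX)\le\mu(\cD)\mu(\cX)$, which is tiny.

Suppose that $\s\in\cD\cap U^+_{W^1}$ and $\s'\in\cA\setminus\cX$. By (P2), with conditional probability at least $1/2$, all $(\xi>\s)$-clusters meeting $W^1$ and all $(\s'>\xi)$-clusters have diameter below $m^{40}$.

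In each of the two pairs, exchange the clusters meeting $W^1$ one at a time, in the order of their smallest sites. At every stage the first coordinate has law $\mu$. Both procedures end with the same first coordinate $\tau$. Indeed, it equals $\xi$ on $W^1$, and the connections from other sites to $W^1$ are determined outside $W$.

If $\tau\in\cA$, the first procedure leaves $\cD$ at some stage, necessarily by exchanging a $(\xi>\s)$-cluster. If $\tau\in\cD$, the second leaves $\cA$ by exchanging a $(\s'>\xi)$-cluster. In either case the event in \eqref{brute} occurs at some stage, for some cube of diameter at most $3m^{40}$. A union bound over stages and cubes concludes the proof.
\end{proof}

\begin{lemma}\label{cover}
Suppose that $W^1$ is covered from $B$ by at most $m^2$ moves $(T_i,B_i,W_i)$ of cost at most $s=m^{26}$. If all pairs $(B_i,W_i)$ are stable, then so is $(B,W)$.
\end{lemma}

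\begin{proof}
The functions $g_0=U_B^+\,\Pi_W\cA$ and $g_i=g_{i-1}U^+_{T_i}$ are increasing, and $g_{i-1}\le U^+_{B_i}$. Write $\Pi=\Pi_{W_i}$. The definition of a move gives $\Pi g_{i-1}\le e^s\,\Pi g_i$. Hence
\[
\Pi(g_{i-1}\cD)\le e^s\,\Pi(g_i\cD)+\min\big\{\Pi(U^+_{B_i}\cD),\ e^s\,\Pi\cA\big\}.
\]
The product $X=\Pi(U^+_{B_i}\cD)\,\Pi\cA$ has tiny mean by stability. Where $\Pi\cA\ge1/2$, the minimum is at most $2X$. The remaining event has probability at most $2\mu(\cD)$, and on it the minimum is at most $(e^sX)^{1/2}$. By Cauchy--Schwarz, the minimum has tiny mean.

For the last index, $\mu(g_i\cD)$ is tiny by Lemma \ref{noise}. Going back to $i=0$ loses a factor at most $m^2\exp(m^{28})$, which preserves tininess.
\end{proof}

\begin{proof}[Proof of Proposition \ref{noneck}]
Take the moves of Proposition \ref{chain}. The translates of $(B_0,W_0)$ are stable by \eqref{brute}. Applying Lemma \ref{cover} $J$ times shows that the translates of $(B_J,W_J)$ by vectors in $Q_{L^8}$ are stable.

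Let $\cO$ be the event that $Q_N\setminus Q_{2L}$ is pure. Apply Lemma \ref{density}(c) and \eqref{brute} to the cube of radius $R^{30}$ around each site of this set. We obtain
\begin{equation}\label{outside}
\mu(\cD\cap\cO)\ge\mu(\cD)/2 .
\end{equation}

We now sweep through $Q_{2L}$ with slope $p=p_J$. Write $\zeta=\zeta_p$ and $t=t_J$, and put
\[
V_k=\{|y|\le20L,\ -20L\le\zeta\le k\},\qquad\Pi_k=\Pi_{V_k},\qquad-20L-1\le k\le20L .
\]
Let $A$ be the cleanliness constant of $p$. Put $b_k=k-5At$ and $S_k=Q_{2L}\cap\{\zeta\le b_k\}$. We claim that
\begin{equation}\label{fill}
\Pi_k(\cO\,U^+_{S_k})\ge e^{-m}\,\Pi_k\cO .
\end{equation}
If $b_k<-10L$, then $S_k$ is empty. Otherwise $t/A\le L$, after enlarging $A$ if necessary. By Proposition \ref{chain}, the set $F_p$ contains the disc of radius $Lm^7$. We use the flat move with $P=\{|y|\le10L,\ |\zeta|\le t/A\}$, centered at height $b_k$, in the domain $\{|y|<15L,\ -15L<\zeta<k-t\}$. We take $B'$ to be the top face. The window lies in $V_k$, the base is pure on $\cO$, and the cost is $\lesssim1$.

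After this move the whole boundary of $D=\{|y|<4L,\ -15L<\zeta<b_k\}$ is pure. Apply Lemma \ref{compare} with $\pi=\pi_0$ and $B'=\emptyset$. By (P1) and \eqref{tv}, with conditional probability at least $1/4$, all sites of $D$ at distance above $5R$ from its complement are pure. The other sites of $S_k$ lie in the target of the flat move. This proves \eqref{fill}.

The target of the $J$-th move is wider than $V_{k+1}^1$. So $\lesssim1$ vertical translates of this move cover $V^1_{k+1}$ from $S_k\cup(Q_N\setminus Q_{2L})$. By Lemma \ref{cover},
\begin{equation}\label{layer}
\mu(\cD\,\cO\,U^+_{S_k}\,\Pi_{k+1}\cA)\quad\text{is tiny.}
\end{equation}
Put $\delta=e^{-m}L^{-2}/2$ and
\[
\mathcal F_k=\{\Pi_k\cO\ge L^{-2},\ \ \Pi_k\cA\le\delta<\Pi_{k+1}\cA\}.
\]
This event depends only on the spins outside $V_k$. On it, \eqref{fill} gives $\Pi_k(\cD\,\cO\,U^+_{S_k})\ge\delta$. By \eqref{layer}, $\delta^2\mu(\mathcal F_k)$ is tiny, and hence so is $\mu(\mathcal F_k)$.

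For the first value of $k$ the set $V_k$ is empty, so $\Pi_k\cA=0$ on $\cD$. For the last value, apply Lemma \ref{compare} with $D=Q_{2L}$, $T=Q_L$, $\cI=\cD_0^c$ and $\pi=\pi_0$. It gives $\Pi_k\cA\ge\frac15\Pi_k\cO$. Thus every configuration of $\cD$ either lies in some $\mathcal F_k$, or has $\Pi_k\cO<L^{-2}$ for some $k$. By FKG in $V_k$,
\[
\mu(\cD\cap\cO\cap\{\Pi_k\cO<L^{-2}\})\le L^{-2}\mu(\cD).
\]
Summing over the $O(L)$ values of $k$ contradicts \eqref{outside}.
\end{proof}

\subsection{Step 2: Relaxation inside the plus phase}
Let $(X_t)$ be the dynamics of Theorem \ref{main}, and let $M=\sum_{x\in\Lambda}\s_x$.

\begin{lemma}\label{anneal}
There is $T_0\le\exp(2R^5)$ such that
\[
\EE_+M(X_{T_0})-\int\EE_\xi M(X_{T_0})\,\pi_0(d\xi)
\]
is negligible. Here the subscript denotes the initial configuration on $\Lambda$.
\end{lemma}

\begin{proof}
Let $\nu$ be a measure on a subset of $\Lambda'$, with $(+)$-boundary condition and fields in $[0,R]$. By \eqref{cov} and \eqref{conn}, two independent samples have only clusters of diameter at most $R$, except with negligible probability $\eta$. Exchange the clusters one at a time. Every intermediate configuration has law $\nu$. By finite energy, a change inside a cube of radius $R$ can be decomposed into single flips at a cost $\exp(CR^4)$. Hence
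\[
\Var_\nu(f)\le e^{R^5}\cE_\nu(f)+2\eta\|f\|_\infty^2\qquad\text{for all }f.
\]
Apply this along the semigroup. A law whose density with respect to $\nu$ is at most $e^2$ then comes within negligible distance of $\nu$ in time $Re^{R^5}$.

Changing every field by at most $1/|\Lambda'|$ changes densities by a factor at most $e^2$. So a dynamics whose field moves between $0$ and $R$, in $R|\Lambda'|$ such stages, follows its equilibrium with negligible error. Let $T_0$ be the total duration. We use two such dynamics.

The first lives on $\Lambda$ and starts from all plus, with a field decreasing from $R$ to $0$. Its initial law is within negligible distance of equilibrium. It dominates $(X_t)$ started from all plus.

The second lives on $\Lambda'$ and starts from $\xi\sim\pi_0$, with a field on $\Lambda'\setminus\Lambda$ increasing from $0$ to $R$. On $\Lambda$ it is dominated by $(X_t)$ started from $\xi$.

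At time $T_0$ both are within negligible distance of $\mu_\Lambda^+$ on $\Lambda$. The lemma follows.
\end{proof}

\subsection{Conclusion of the proof of Theorem \ref{main}}
Let
\[
\cD_0=\{\s:\ \EE_+M(X_{T_0})-\EE_\s M(X_{T_0})>1/10\}.
\]
This event is decreasing and depends on the spins of $\Lambda$. By Lemma \ref{anneal} and Markov's inequality, $\pi_0(\cD_0)\le1/2$.

Suppose that $\cD_0$ is not empty. Let $\gamma$ be the principal eigenvalue of the dynamics of $\mu$ killed on leaving $\cD_0$. The survival probability is a decreasing function of the initial configuration. So is its normalized limit, the principal eigenfunction $f\ge0$. Apply Proposition \ref{noneck} to the level sets of $f^2$, and write $\s^x$ for $\s$ flipped at $x$. By Cauchy--Schwarz,
\[
e^{-m^{130}}\mu(f^2)\le\sum_{x\in\Lambda'}\mu\big(|f^2(\s)-f^2(\s^x)|\big)\le C\big(|\Lambda'|\,\cE_\mu(f)\,\mu(f^2)\big)^{1/2}.
\]
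Thus $\gamma\ge c\,|\Lambda'|^{-1}\exp(-2m^{130})$. From any initial configuration, the probability of staying in $\cD_0$ up to time $T=\exp(3m^{130})$ is at most $\exp(C|\Lambda'|-\gamma T)\le1/20$. By domination, $(X_t)$ started from all minus also leaves $\cD_0$ by time $T$ with probability at least $19/20$.

From a configuration outside $\cD_0$, the monotone coupling meets a copy started from all plus within time $T_0$, with probability at least $19/20$. By the strong Markov property, all initial configurations have coalesced by time $T+T_0$ with probability at least $9/10$. Hence
\[
\Tmix\le T+T_0\le\exp(L^{131\eps}).
\]
Since $\eps$ was arbitrary, Theorem \ref{main} follows.\qed

\begin{thebibliography}{LMST}

\bibitem[vdB]{vdB} J. van den Berg, \emph{A uniqueness condition for Gibbs measures, with application to the 2-dimensional Ising antiferromagnet}, Comm. Math. Phys. 152 (1993).

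\bibitem[Bi]{Bi} A. Bianchi, \emph{Glauber dynamics on nonamenable graphs: boundary conditions and mixing time}, arXiv:0712.0489.

\bibitem[Bo]{Bo} T. Bodineau, \emph{Slab percolation for the Ising model}, Probab. Theory Related Fields 132 (2005); \emph{Translation invariant Gibbs states for the Ising model}, ibid. 135 (2006).

\bibitem[BIV]{BIV} T. Bodineau, D. Ioffe, Y. Velenik, \emph{Rigorous probabilistic analysis of equilibrium crystal shapes}, J. Math. Phys. 41 (2000).

\bibitem[CL]{CL} L. Caffarelli, R. de la Llave, \emph{Planelike minimizers in periodic media}, Comm. Pure Appl. Math. 54 (2001).

\bibitem[CMST]{CMST} P. Caputo, F. Martinelli, F. Simenhaus, F. L. Toninelli, \emph{``Zero'' temperature stochastic 3D Ising model and dimer covering fluctuations: a first step towards interface mean curvature motion}, arXiv:1007.3599.

\bibitem[CMR]{CMR} L. Chayes, J. Machta, O. Redner, \emph{Graphical representations for Ising systems in external fields}, J. Stat. Phys. 93 (1998).

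\bibitem[DGR]{DGR} H. Duminil-Copin, S. Goswami, A. Raoufi, \emph{Exponential decay of truncated correlations for the Ising model in any dimension for all but the critical temperature}, Comm. Math. Phys. 374 (2020).

\bibitem[GG]{GG} S. Ganguly, R. Gheissari, \emph{Polynomial mixing for 2D Ising with plus boundary conditions}, arXiv:2611.31180.

\bibitem[GS]{GS} R. Gheissari, A. Sinclair, \emph{Low-temperature Ising dynamics with random initializations}, arXiv:2106.11296.

\bibitem[HF]{HF} D. A. Huse, D. S. Fisher, \emph{Dynamics of droplet fluctuations in pure and random Ising systems}, Phys. Rev. B 35 (1987).

\bibitem[LL]{LL} B. Laslier, E. Lubetzky, \emph{GFF for 3D Ising interfaces in three moves of Tetris}, arXiv:2611.16943.

\bibitem[LMST]{LMST} E. Lubetzky, F. Martinelli, A. Sly, F. L. Toninelli, \emph{Quasi-polynomial mixing of the 2D stochastic Ising model with ``plus'' boundary up to criticality}, arXiv:1012.1271.

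\bibitem[Ma]{Ma} F. Martinelli, \emph{On the two-dimensional dynamical Ising model in the phase coexistence region}, J. Stat. Phys. 76 (1994).

\bibitem[MSW]{MSW} F. Martinelli, A. Sinclair, D. Weitz, \emph{Glauber dynamics on trees: boundary conditions and mixing time}, Comm. Math. Phys. 250 (2004).

\bibitem[MT]{MT} F. Martinelli, F. L. Toninelli, \emph{On the mixing time of the 2D stochastic Ising model with ``plus'' boundary conditions at low temperature}, arXiv:0905.3040.

\bibitem[Pi]{Pi} A. Pisztora, \emph{Surface order large deviations for Ising, Potts and percolation models}, Probab. Theory Related Fields 104 (1996).

\bibitem[Sh]{Sh} S. Sheffield, \emph{Random surfaces}, Ast\'erisque 304 (2005).

\bibitem[Su]{Su} N. Sugimine, \emph{A lower bound on the spectral gap of the 3-dimensional stochastic Ising models}, J. Math. Kyoto Univ. 42 (2002).

\end{thebibliography}

\end{document}
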